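\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\TM}{\tilde{M}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\gap}{\operatorname{gap}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Cohomology of spaces of knots in codimension two]{Cohomology classes of spaces of knots in codimension two\\ derived from equivariant triple intersections}
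\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every component of the space of classical knots has the homotopy type of a finite complex. We prove that no component of the space of $2$-knots does: all its Betti numbers in positive degrees are infinite. More generally, for every $n\geq 2$ and every smooth knot $K$ of $S^n$ in $S^{n+2}$, the group $\pi_{n-1}(\Emb(S^n,S^{n+2}),K)$ has infinite rank. For the trivial knot, this is due to Budney and Gabai.

We also prove that every Seifert solid of every $2$-knot is homotopic to infinitely many pairwise non-isotopic ones.

Both results come from characteristic classes of topological bundles whose fibre is a homology $S^1\times S^{n+1}$. These classes are triple linking numbers of distant lifts of the diagonal in an infinite cyclic covering of the space of pairs of points. They are modelled on Lescop's cube of the equivariant linking pairing.
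\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

Let $\CK_n$ be the space of {\em long knots,\/} that is of smooth embeddings of $D^n$ into $D^{n+2}$ that are standard near the boundary, and let $\CK_n(K)$ be the component of $K$. For $n=1$, the components have been described by Hatcher \cite{Ha} and Budney \cite{Bu}. Each of them has the homotopy type of a finite complex, see also \cite{HM}. In codimension at least three, the calculus of embeddings \cite{GW} shows that spaces of long knots have finitely generated homotopy groups. Neither theory applies to $\CK_n$ for $n\geq 2$. The problem considered here is to decide which components of this space, if any, enjoy similar finiteness properties.

In 2019, Budney and Gabai \cite{BG1} proved that $\pi_0\Diff_{\partial}(S^1\times D^3)$ is not finitely generated, and that the trivial $2$-knot $U$ bounds infinitely many non-isotopic $3$-balls. Together with its sequel \cite{BG2}, their work shows that $\pi_{n-1}\CK_n(U)$ has infinite rank for all $n\geq 2$. Graph cocycles on spaces of long knots have been studied by Yoshioka \cite{Yo}, among others. Infinitely generated mapping class groups have since been found for many non-simply connected $4$-manifolds, by Watanabe \cite{Wa2}, Lin, Xie and Zhang \cite{LXZ} and Niu \cite{Niu}; see also Cha's article \cite{Cha}. To my knowledge, none of these works treats arbitrary $2$-knots.

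Of course, a family of trivial knots can be inserted into any knot $K$ by connected sum. The difficulty is to show that it remains non-trivial there. Connected sum with $K$ has no evident left inverse, and the exterior of $K$ is in general neither aspherical nor fibred.

Our tool comes from dimension $3$. After Kontsevich \cite{Ko} and Kuperberg and Thurston \cite{KT}, Lescop \cite{Le1,Le2} defined an invariant of a $3$-manifold $M$ with first Betti number one, equipped with a framed knot, as an equivariant triple intersection in an infinite cyclic covering of the configuration space of two points of $M$. March\'e had proposed a related construction \cite{Mar}. The three chains that she intersects exist whatever the Alexander module of $M$ is, because some polynomial in the covering transformation annihilates the class of the diagonal. This is exactly the feature that we need. The idea of applying such triple intersections to bundles of $4$-manifolds is due to Watanabe, who used it for some products with a circle in \cite{Wa2}.

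\subsection{Introduction to the results}

\begin{theorem}
\label{thmmain}
Let $n\geq 2$, and let $K\in\CK_n$ be any long knot. The algebra $H^{\ast}(\CK_n(K);\RR)$ contains a free graded-commutative algebra on infinitely many generators of degree $n-1$. These generators are linearly independent as homomorphisms from $\pi_{n-1}\CK_n(K)$ to $\RR$.
\end{theorem}

\begin{corollary}
\label{corclosed}
For any $n\geq 2$ and any smooth knot $K\colon S^n\rightarrow S^{n+2}$, the abelianisation of $\pi_{n-1}(\Emb(S^n,S^{n+2}),K)$ has infinite rank. Every component of $\Emb(S^2,S^4)$ has infinite Betti numbers in all positive degrees.
\end{corollary}

Now let $X$ be the exterior of a smooth $2$-knot, with $\partial X=S^1\times S^2$. Let $\Sigma\subset X$ be a {\em Seifert solid,\/} that is a compact connected oriented smooth hypersurface with boundary $\{1\}\times S^2$. For a homeomorphism $\varphi$ of $X$ that fixes $\partial X$ pointwise, let $w(\varphi(\Sigma))$ be the number of lifts of $\Sigma$ that meet a given lift of $\varphi(\Sigma)$ in the infinite cyclic covering of $X$.

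\begin{theorem}
\label{thmseifert}
For any Seifert solid $\Sigma$ of any smooth $2$-knot, there are diffeomorphisms $\varphi_1,\varphi_2,\dots$ of $X$, equal to the identity near $\partial X$ and homotopic to the identity relative to $\partial X$, with the following property. If a homeomorphism $\varphi$ is topologically isotopic to $\varphi_i$ relative to $\partial X$, then $w(\varphi(\Sigma))\geq i$.

In particular, the solids $\varphi_i(\Sigma)$ represent infinitely many classes for topological ambient isotopy relative to $\partial X$.
\end{theorem}

The exteriors of the $\varphi_i(\Sigma)$ are all diffeomorphic. Thus a fibred $2$-knot always has infinitely many non-isotopic fibres, whereas the fibre of a classical fibred knot is unique.

The families that we use are of a known kind. They are Borromean surgeries in the sense of Watanabe \cite{Wa1,Wa2}, and they are closely related to the barbell maps of \cite{BG1,BG2}. Our contribution is to detect them in every knot exterior. To do so, we keep only those coefficients of the equivariant triple intersection whose three exponents are far apart. These coefficients need neither a compactification nor a parallelisation, so that they make sense for topological bundles.

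In the rest of this section, we define the invariants, state their properties, and deduce the results above. The properties are proved in Section~\ref{secproofs}. The appendix contains two Borromean computations.

\subsection{Conventions}

Throughout, $d=n+2\geq 4$ and $e=d-3=n-1$. Manifolds are oriented, homology and cohomology have real coefficients, and $\Diff_{\partial}$ denotes the group of diffeomorphisms that are the identity near the boundary. Cohomology with supports is sheaf cohomology \cite{Br}. On a smooth manifold, it is computed by the differential forms with the prescribed supports, for all the families of supports that we use. Homeomorphisms act on cohomology by push-forward. The signs that we write as $\pm$ will not matter.

\subsection{On triple linking numbers}

We need a version of Massey's triple linking number \cite{Mas}. Let $W$ be a compact submanifold, possibly of codimension zero, of a topological manifold $Y$. Let $H_b^{\ast}(Y\setminus W)$ be the cohomology of $Y\setminus W$ with supports that are relatively compact in $Y$. There is an exact sequence
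\begin{equation}
\label{eqres}
H_c^p(Y)\longrightarrow H_b^p(Y\setminus W)\longrightarrow H^{p+1}(Y,Y\setminus W)\longrightarrow H_c^{p+1}(Y),
\end{equation}
whose middle map is called the {\em residue.\/} When $W$ is closed, connected and of codimension $p+1$, the residue of a class is the Thom class $[W]$ multiplied by the value of the class on a meridian sphere of $W$.

Say that $Y$ is {\em displaceable\/} if the map $H_c^{\ast}(Y)\rightarrow H^{\ast}(Y)$ is zero. Euclidean spaces are displaceable.

\begin{lemma}
\label{lemdisp}
An infinite cyclic covering $Y$ of a compact manifold is displaceable if $H_{\ast}(Y)$ is finite-dimensional.
\end{lemma}
\begin{proof}
The homology of $Y$ is carried by a compact set, and hence by any translate of this set. Some translate avoids the support of a given compactly supported class.
\end{proof}

\begin{definition}
Let $W_1$, $W_2$, $W_3$ be disjoint compact submanifolds of $Y$, and let $r_i\in H^{p_i+1}(Y,Y\setminus W_i)$. A {\em primitive\/} of $r_i$ is a class $g_i$ with residue $r_i$ in the cohomology of $Y\setminus W_i$ with supports that are relatively compact in $Y$ and disjoint from the two other $W_j$.
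\end{definition}

A class of $H_b^{p_i}(Y\setminus W_i)$ with residue $r_i$ comes from a primitive exactly when it restricts to zero on the two other $W_j$. The product of two of the primitives has compact support in $Y^{\circ}=Y\setminus(W_1\cup W_2\cup W_3)$.

\begin{lemma}
\label{lemmu}
Assume that $Y$ is displaceable, without boundary and of dimension $p_1+p_2+p_3$, and that the three primitives exist. Then
$$\mu(r_1,r_2,r_3)=\int_{Y^{\circ}}g_1g_2g_3$$
does not depend on their choice.
\end{lemma}
\begin{proof}
Since $g_2g_3\in H_c^{\ast}(Y^{\circ})$, the integral only depends on $g_1$ through its image in $H^{\ast}(Y^{\circ})$. By \eqref{eqres}, the difference between two choices of $g_1$ comes from $H_c^{\ast}(Y)$, so that its image in $H^{\ast}(Y^{\circ})$ vanishes. The same holds for $g_2$ and $g_3$.
\end{proof}

\subsection{The construction of $\Theta_{a,b,c}$}

Fix a closed smooth $d$-manifold $M$ with the real homology of $S^1\times S^{d-1}$. Let $\TM$ be its connected infinite cyclic covering, and let $t$ generate the covering group. As in \cite{Le1}, consider the infinite cyclic covering
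$$Z=\frac{\TM\times\TM}{(x,y)\sim(tx,ty)}$$
of $M\times M$. Its covering group is generated by $\tau[x,y]=[x,ty]$, and the preimage of the diagonal is the disjoint union of the
$$\Delta_m=\{[x,t^mx]\}=\tau^m(\Delta_0),\qquad m\in\ZZ.$$
For $I\subset\ZZ$, we write $\Delta_I=\bigcup_{m\in I}\Delta_m$.

The homology of $\TM$ is finite-dimensional, by an argument of Milnor \cite{Mi}. Indeed, the Wang sequence shows that $t-1$ is onto on $H_i(\TM)$ for $1\leq i\leq d-2$. Hence the finitely generated $\RR[t^{\pm1}]$-module $H_i(\TM)$ has rank zero for $i\neq d-1$, and also for $i=d-1$ since $\chi(M)=0$. As $Z$ fibres over $M$ with fibre $\TM$, the space $H_{\ast}(Z)$ is finite-dimensional too.

Fix a polynomial $\delta$ such that $\delta(0)\neq 0$ and $\delta(\tau)$ annihilates $H_{\ast}(Z)$. By Poincar\'e duality, $\delta(\tau)$ also annihilates $H_c^{\ast}(Z)$. Set
$$A(t)=\delta(t)^{e+1}=\sum_{m=0}^{\ell}A_mt^m,\qquad A_0A_{\ell}\neq 0,\qquad I=\{0,1,\dots,\ell\},$$
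and set $A_m=0$ for $m\notin I$.

Let $\CG(M)$ be the group of homeomorphisms of $M$ that act trivially on $H^1(M)$ and $H^d(M)$. An element $\varphi$ of $\CG(M)$ acts on $Z$ by $[x,y]\mapsto[\tilde{\varphi}x,\tilde{\varphi}y]$, for any lift $\tilde{\varphi}$ of $\varphi$. This action commutes with $\tau$ and preserves each $\Delta_m$. Thus an $M$-bundle $E\rightarrow B$ with structure group $\CG(M)$ has an associated $Z$-bundle $P\rightarrow B$, with a transformation $\tau$ and with subbundles that we still denote by $\Delta_m$. Each of them is a copy of $E$. Set
$$r=A(\tau)[\Delta_0]\in H^d(P,P\setminus\Delta_I).$$
When $B$ is a closed $e$-manifold, $P$ has dimension $3(d-1)$, and it is displaceable by Lemma~\ref{lemdisp}. For $(a,b,c)\in\ZZ^3$, set
$$\gap(a,b,c)=\min(|a-b|,|b-c|,|c-a|).$$

\begin{theorem}
\label{thmtheta}
There is an integer $D\geq\ell$, depending only on $M$ and $\delta$, with the following property. Whenever $\gap(a,b,c)>2D$, there is a class
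$$\Theta_{a,b,c}\in H^{e}(B\CG(M))$$
whose value on any $M$-bundle $E$ with structure group $\CG(M)$ over a closed stably framed smooth $e$-manifold is
$$\Theta_{a,b,c}(E)=\mu(\tau^ar,\tau^br,\tau^cr).$$
For a fixed $E$, this number vanishes when $\gap(a,b,c)$ is large enough.
\end{theorem}

The statement includes the existence of the three primitives. A class of $H_b^{d-1}(P\setminus\Delta_I)$ with residue $r$ will be called a {\em propagator.\/} Propagators play the part of the chains $G_X$ of \cite{Le1}, and $\Theta_{a,b,c}$ is the intersection number of three translates of a propagator. Because of the gap, at most one of the translates is singular along any given $\Delta_m$.

\subsection{A few properties of $\Theta_{a,b,c}$}

Consider the boundary connected sum
$$V=(S^1\times D^{d-1})\,\natural\,(S^{d-2}\times D^2)\,\natural\,(S^{d-2}\times D^2).$$
Its {\em cores\/} are the core circle $C_0$ and the core spheres $C_1$ and $C_2$ of the three summands. The next two lemmas are proved in the appendix.

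\begin{lemma}
\label{lemmodel}
There are a bundle $\CV\rightarrow S^e$ with fibre $V$ and structure group $\Diff_{\partial}(V)$, and closed forms $\tilde{u}_0$, $\tilde{u}_1$, $\tilde{u}_2$ on $\CV$, of degrees $1$, $d-2$, $d-2$, such that
\begin{itemize}
\item near $\partial\CV=S^e\times\partial V$, the $\tilde{u}_i$ are pulled back from $V$,
\item their restrictions $u_i$ to the fibre $V$ over the basepoint represent the basis of the reduced cohomology of $V$ dual to $(C_0,C_1,C_2)$,
\item $\int_{\CV}\tilde{u}_0\wedge\tilde{u}_1\wedge\tilde{u}_2=\pm1$.
\end{itemize}
\end{lemma}

\begin{lemma}
\label{lemlink}
There is a link in $\RR^d$, made of a circle and two $(d-2)$-spheres with trivial normal bundles, such that the circle has linking number zero with both spheres, and such that $\mu=\pm1$ for the Thom classes of the three components.
\end{lemma}

Say that an embedding $j\colon V\rightarrow M$ is {\em Borromean of type $k\in\ZZ$\/} if it maps the cores onto the link of Lemma~\ref{lemlink} inside an open ball $O\subset M$, and if there are lifts $V_0$ of $j(V)$ and $\tilde{O}$ of $O$ in $\TM$ such that the three cores of $V_0$ lie in $t^{k_0}\tilde{O}$, $t^{k_1}\tilde{O}$ and $t^{k_2}\tilde{O}$, respectively, where
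$$(k_0,k_1,k_2)=(0,k,3k).$$
Let $E(j)$ be the $M$-bundle obtained from $S^e\times M$ by replacing $S^e\times j(V)$ with $\CV$.

\begin{proposition}
\label{propsur}
Set $N(a,b,c)=\sum_{m\in\ZZ}A_{m-a}A_{m-b}A_{m-c}$. If $j$ is Borromean of type $k$ and if $\gap(a,b,c)>2D$, then
$$\Theta_{a,b,c}(E(j))=\sum_{\varepsilon=\pm1}\;\sum_{\sigma}\pm N\left(a+\varepsilon k_{\sigma(0)},\,b+\varepsilon k_{\sigma(1)},\,c+\varepsilon k_{\sigma(2)}\right),$$
where $\sigma$ runs over the permutations of $\{0,1,2\}$.
\end{proposition}

When $d=4$, the class $\Theta_{a,b,c}$ is a homomorphism from $\pi_0\CG(M)$ to $\RR$. It then bounds the displacement of homeomorphisms from below.

\begin{proposition}
\label{propbound}
Let $d=4$, and let $h\colon\TM\rightarrow\RR$ be a continuous map such that $h(tx)=h(x)+1$. There is a constant $R$ with the following property. If $\varphi\in\CG(M)$ has a lift such that $|h\circ\tilde{\varphi}-h|\leq s$, then $\Theta_{a,b,c}(\varphi)=0$ whenever $\gap(a,b,c)>4s+R$.
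\end{proposition}

\subsection{The derived results on knots}

\begin{proof}[Proof of Theorem~\ref{thmmain}]
Let $X$ be the exterior of $K$ in $D^d$. It is a homology circle with boundary $S^1\times S^n$, and $M=X\cup(S^1\times D^{n+1})$ has the homology of $S^1\times S^{d-1}$. Since $\Omega^nSO(2)$ is contractible, we may replace long knots by embeddings of $D^n\times D^2$ that are standard near $\partial D^n\times D^2$. The group $\Diff_{\partial}(D^d)$ fibres over the orbit of such an embedding, which is a union of components, with fibre $\Diff_{\partial}(X)$. This yields a map
$$\CK_n(K)\longrightarrow B\Diff_{\partial}(X)\longrightarrow B\CG(M),$$
by which we pull back the classes
$$\Theta_i=\Theta_{0,\,-iq,\,\ell-3iq},\qquad q=2D+1,\quad i\geq1.$$
The gap of the triple that defines $\Theta_i$ is $iq$.

Write $K=K\sharp U$, where the trivial summand lies in a ball $\BB$. Put the link of Lemma~\ref{lemlink} in a small ball $O\subset\BB\cap X$, and join its circle to its two spheres by two arcs in $O$. A regular neighbourhood of the result is the image of a Borromean embedding $j_0$ of type $0$. A finger move of one of the arcs across $U$, along a path that avoids the link, changes this arc by a meridian of $U$. Perform $iq$ such moves on the first arc and $3iq$ on the second one. We get a Borromean embedding $j_i\colon V\rightarrow\BB\cap X$ of type $iq$ that is isotopic to $j_0$ in $\BB$. Let $\xi_i\in\pi_eB\Diff_{\partial}(\BB\cap X)$ be the class defined by $\CV$ and $j_i$.

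Let us compute $\Theta_i(\xi_{i'})$, for $i\geq 1$ and $i'\geq0$, from Proposition~\ref{propsur} with $k=i'q$. The function $N$ vanishes unless its arguments are within $\ell$ of one another. For a non-zero term, the three multiples of $q$
$$\varepsilon k_{\sigma(0)},\qquad\varepsilon k_{\sigma(1)}-iq,\qquad\varepsilon k_{\sigma(2)}-3iq$$
are therefore within $2\ell<q$ of one another, and hence equal. Then $\varepsilon i'\{0,1,3\}$ is a translate of $i\{0,1,3\}$. This forces $i'=i$ and $\varepsilon=1$, and then $\sigma$ must be the identity. Since $N(0,0,\ell)=A_0A_{\ell}^2$, we find
\begin{equation}
\label{eqdual}
\Theta_i(\xi_i)=\pm A_0A_{\ell}^2\neq0,\qquad\Theta_i(\xi_{i'})=0\quad\mbox{for }i'\neq i.
\end{equation}

The class $\xi_i\xi_0^{-1}$ vanishes in $\pi_eB\Diff_{\partial}(\BB)$. By the fibration above, applied to $(\BB,U)$, it is the image of some $\kappa_i\in\pi_e\CK_n(U)$. According to \eqref{eqdual}, $\Theta_i(K\sharp\kappa_{i'})\neq 0$ if and only if $i=i'$. This proves the second assertion.

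For a sequence $i_1\leq\dots\leq i_p$, consider the map
$$K\sharp\kappa_{i_1}\sharp\cdots\sharp\kappa_{i_p}\colon(S^e)^p\rightarrow\CK_n(K).$$
It pulls $\Theta_i$ back to a non-zero multiple of the sum of the fundamental cohomology classes of the factors whose index is $i$. Assume that the indices are distinct if $e$ is odd. Then $\Theta_{i_1}\cdots\Theta_{i_p}$ does not vanish on this cycle, whereas the monomials of length $p$ associated with the other sequences do. Hence these monomials are linearly independent.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corclosed}]
Restriction to a hemisphere gives a homotopy fibration
$$\CK_n\longrightarrow\Emb(S^n,S^{n+2})\longrightarrow SO(n+3)/SO(2).$$
Its base is simply connected and has finitely generated homotopy groups. This gives the result for $n\geq3$. For $n=2$, the group $\pi_1(\Emb(S^2,S^4),K)$ is the quotient of $\pi_1\CK_2(K)$ by a finitely generated subgroup. By the last assertion of Theorem~\ref{thmtheta}, almost all the $\Theta_i$ vanish on this subgroup. These $\Theta_i$ come from classes of degree one on the component of $K$ in $\Emb(S^2,S^4)$. The monomials in those classes are independent, since their pull-backs are.
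\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmseifert}]
Keep the notation above, and identify $X$ with the exterior of the associated long knot. Let $\psi_i$ be the monodromy of $\xi_i$. It is supported in $\BB\cap X\cong S^1\times D^3$. Since this manifold is aspherical and $H^1(S^1\times D^3,S^1\times S^2;\ZZ)=0$, the map $\psi_i$ is homotopic to the identity relative to $\partial X$.

Close $\Sigma$ up in $M$ with $\{1\}\times D^3$. Choose $h$ as in Proposition~\ref{propbound} so that the lifts of this closed hypersurface are the sets $h^{-1}(m)$, for $m\in\ZZ$. Let $\varphi$ be isotopic to $\psi_i$ relative to $\partial X$. Extend it by the identity to $M$, let $\tilde{\varphi}$ be the lift that fixes the preimage of $\partial X$, and set $w=w(\varphi(\Sigma))$.

The connected set $\tilde{\varphi}(h^{-1}(0))$ meets $h^{-1}(0)$, and it meets exactly $w$ of the $h^{-1}(m)$. Thus $|h|<w$ on this set. The connected non-compact sets $\{h\leq-w\}$ and $\{h\geq w+1\}$ therefore miss the frontier of the compact set $\tilde{\varphi}(h^{-1}([0,1]))$, and hence they miss that set. It follows that $|h\circ\tilde{\varphi}-h|\leq w+1$. Since $\Theta_i(\varphi)\neq0$, Proposition~\ref{propbound} gives
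$$iq\leq4(w+1)+R.$$
A subsequence of $(\psi_i)$ has the required property. As each $w(\varphi_i(\Sigma))$ is finite, an isotopy class contains only finitely many of the $\varphi_i(\Sigma)$.
\end{proof}

\begin{remark}
The topological isotopies of Theorem~\ref{thmseifert} fix a tubular neighbourhood of the knot, and this matters. The Alexander trick in $\BB$, centred at a point of the knot, joins $\psi_i$ to the identity through homeomorphisms of $S^4$ that fix only the knot itself.
\end{remark}

\section{Proofs of the properties of the invariants}
\label{secproofs}

\subsection{On propagators}

Since $A(\tau)$ annihilates $H_c^d(Z)$, the sequence \eqref{eqres} provides a propagator $g_0$ on the fibre $Z$. Choose $D\geq\ell$ so that the support of some representative of $g_0$ misses $\Delta_m$ for $|m|>D$.

\begin{lemma}
\label{lemprop}
Let $B$ be a compact manifold with the homotopy type of a complex of dimension at most $e$, and let $E\rightarrow B$ be an $M$-bundle with structure group $\CG(M)$. Then $P$ has a propagator $g$, and $g$ restricts to zero on $\Delta_m$ for $|m|>D$.
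\end{lemma}
\begin{proof}
We may assume that $B$ is connected. The Leray spectral sequence
$$H^p(B;H_c^{p'}(Z))\Rightarrow H_c^{p+p'}(P)$$
has at most $e+1$ non-zero columns, and $\delta(\tau)$ annihilates each of them. Thus $A(\tau)$ annihilates $H_c^d(P)$, and $g$ exists by \eqref{eqres}.

The restriction of $g$ to a fibre has the same residue as $g_0$. Their difference comes from $H_c^{d-1}(Z)$, and $Z$ is displaceable. For $|m|>D$, the class $g_{|\Delta_m}\in H^{d-1}(E)$ therefore vanishes on the fibre $M$. Now $H^{d-1}(E)\rightarrow H^{d-1}(M)$ is injective. Indeed, the only other possible contributions to $H^{d-1}(E)$ in the Serre spectral sequence are $H^{d-2}(B;H^1(M))$ and $H^{d-1}(B;H^0(M))$, and they vanish since $d-2>e$.
\end{proof}

\subsection{Proof of invariance}

We prove Theorem~\ref{thmtheta}. Let $\gap(a,b,c)>2D$, and let $B$ be as in Lemma~\ref{lemprop}. The sets $\Delta_{I+a}$, $\Delta_{I+b}$ and $\Delta_{I+c}$ are disjoint, and $\tau^ag$ restricts to zero on the last two. Thus $\tau^ar$ has a primitive, and so have $\tau^br$ and $\tau^cr$. When $B$ is a closed $e$-manifold, the number $\mu(\tau^ar,\tau^br,\tau^cr)$ is well-defined by Lemma~\ref{lemmu}. It is additive under disjoint union.

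Assume that the bundle extends over a compact smooth $(e+1)$-manifold $B'$ with boundary $B$. After removing the closed components of $B'$, we may apply Lemma~\ref{lemprop} to $B'$. The three primitives over $B'$ restrict to primitives over $B$. Their product is a compactly supported class on a manifold with boundary, and $\mu$ is the integral of this class over the boundary. Hence $\mu=0$.

We have thus defined a homomorphism from the framed bordism group $\Omega_e^{\mathrm{fr}}(B\CG(M))$ to $\RR$. By Serre's finiteness theorem, the Hurewicz map from $\Omega_e^{\mathrm{fr}}(B\CG(M))\otimes\RR$ to $H_e(B\CG(M))$ is an isomorphism. This defines $\Theta_{a,b,c}$.

Finally, for a fixed bundle, the support of $g$ is relatively compact. Its three translates are disjoint when the gap is large, and then $\mu=0$. \qed

\subsection{The dependence on the displacement}

We prove Proposition~\ref{propbound}. Here $e=1$ and $A=\delta^2$. Consider the compact sets
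$$Z_L=\{[x,y]\in Z;\;|h(y)-h(x)|\leq L\}.$$
They satisfy $\tau(Z_L)\subset Z_{L+1}$, and $\tau^m(Z_L)\cap Z_L=\emptyset$ for $|m|>2L$. Choose $L_0\geq\ell$ such that the cycle $\delta(\tau)\Delta_0$ bounds in $Z_{L_0}$.

There is also a constant $L_1\geq\ell$ such that, for any $L$ and any cycle $z$ of $Z_L$, the cycle $\delta(\tau)z$ bounds in $Z_{L+L_1}$. To see this, lift a triangulation of $M\times M$ to $Z$. Its chain complex is finite and free over the principal ideal domain $\RR[\tau^{\pm1}]$, and its homology is annihilated by $\delta(\tau)$. It is therefore a direct sum of two-term complexes of modules of rank one whose differentials divide $\delta(\tau)$. Thus $\delta(\tau)$ has an equivariant chain homotopy to zero, and such a homotopy moves supports by a bounded amount.

Let $\Phi$ be the action of $\varphi$ on $Z$, so that $\Phi(Z_L)\subset Z_{L+2s}$ and
$$P=\frac{Z\times[0,1]}{(z,1)\sim(\Phi(z),0)}.$$
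Let $T_L$ be the image of $(Z_L\times[0,1])\cup(Z_{L+2s}\times\{0\})$ in $P$. The $5$-cycle $\delta(\tau)\Delta_0$ of $P$ lies in $T_{L_0}$. Its class vanishes in
$$H_5(T_{L_0},Z_{L_0+2s})\cong H_4(Z_{L_0}),$$
so that it is homologous in $T_{L_0}$ to a cycle $z$ of $Z_{L_0+2s}$. Applying $\delta(\tau)$ once more, we see that $A(\tau)\Delta_0$ bounds in $T=T_{L_0+L_1}$.

Set $R=2(L_0+L_1+D)$, and let $\gap(a,b,c)>4s+R$. The translates of the compact set $T$ by $\tau^a$, $\tau^b$ and $\tau^c$ are pairwise disjoint, and so are those of a small open neighbourhood $T'$ of $T$. By Poincar\'e duality, $r$ vanishes in $H_c^4(T')$. Thus there is a propagator supported in $T'$. Its three translates are primitives, and their product is zero. \qed

\subsection{Normalising the propagator}
\label{subnorm}

We begin the proof of Proposition~\ref{propsur}. Its scheme is that of the surgery formulae of \cite{KT,Le2,Wa1}. From now on, everything is smooth and we use differential forms.

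Identify $V$ with $j(V)$, and let $V^+$ be the union of $V$ and an exterior collar. Set $V_m=t^mV_0$, and define $V_m^+$ similarly. Let $C_i$ now denote the cores of $V_0$. The {\em $m$-th box\/} is the image $Q_m$ of $V_0^+\times V_m^+$ in $Z$. The boxes are disjoint, $\tau(Q_m)=Q_{m+1}$, and $\Delta_m$ is the only lift of the diagonal that meets $Q_m$. Set
$$M_I=\TM\setminus\Bigl(\bigcup_{m\in I}\inte(V_m^+)\cup\bigcup_{m\notin I}V_m^+\Bigr).$$
This is a manifold with boundary $\bigcup_{m\in I}\partial V_m^+$. Define $M_{-I}$ in the same way from $-I$. The products $V_0\times M_I$ and $M_{-I}\times V_0$ embed disjointly in $Z\setminus\Delta_I$. Finally, set $u_{\ast}=\tilde{u}_{\ast}=1$.

\begin{lemma}
\label{lemnorm}
There is a closed form $g$ on $Z\setminus\Delta_I$ that represents a propagator, and such that
\begin{enumerate}
\item $g$ vanishes near $Q_m$ for $m\notin I$,
\item $g=\sum_{i\in\{\ast,0,1,2\}}u_i(x)\wedge\beta_i(y)$ on $V_0\times M_I$,
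\item $g=\sum_{i\in\{\ast,0,1,2\}}\beta'_i(x)\wedge u_i(y)$ on $M_{-I}\times V_0$,
\end{enumerate}
where the $\beta_i$ and the $\beta'_i$ are closed compactly supported forms on $M_I$ and $M_{-I}$, respectively. For $i\in\{0,1,2\}$, the residues of $\beta_i$ and $\beta'_i$ along the $V_m^+$ are
$$\pm\sum_mA_m[t^mC_i]\qquad\mbox{and}\qquad\pm\sum_mA_m[t^{-m}C_i].$$
\end{lemma}
\begin{proof}
Start with any representative $g$ of $g_0$, and let $m\notin I$. The space $H_{d-1}(Q_m)$ is generated by the $C_0\times t^mC_i$ and the $C_i\times t^mC_0$, for $i=1,2$. The circle $C_0$ bounds a disc in $\tilde{O}$. By the Stokes theorem, the integrals of $g$ over these cycles are combinations of linking numbers of a translate of $C_0$ with a translate of $C_i$. These numbers vanish, whether the two translates lie in the same lift of $O$ or not. Thus $g$ is exact near $Q_m$. Only finitely many boxes meet its support, and we get (1) by subtracting an exact form.

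The restriction of $g$ to $V_0\times M_I$ now has compact support. By the K\"unneth formula, it reads $\sum u_i\wedge\beta_i+d\eta$, where $\eta$ has compact support in $V_0\times M_I$. Extend $\eta$ to a form supported in a small neighbourhood of its support, and subtract $d\eta$. This gives (2) and preserves (1). We get (3) in the same way, without affecting (1) and (2).

Let $m\in I$. The residue of $\beta_i$ along $V_m^+$ is determined by the integrals of $\beta_i$ over the boundaries of the relative cycles $F$ of $V_m^+$ of dimension $d-\dim C_i$. The chain $C_i\times F$ lies in $Q_m$, and
$$\int_{\partial F}\beta_i=\pm\int_{C_i\times\partial F}g=\pm A_m\langle C_i\times F,\Delta_m\rangle=\pm A_m\langle t^mC_i,F\rangle.$$
Here the brackets are algebraic intersections, and the signs only depend on $i$. The computation for $\beta'_i$ is the same, with $\Delta_m=\{[t^{-m}y,y]\}$.
\end{proof}

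Let $P$ be the $Z$-bundle associated with $E(j)$, and let $\mathbf{Q}_m\subset P$ be the subbundle with fibre $Q_m$. Outside $\Delta_I$ and the interiors of the $\mathbf{Q}_m$ for $m\in I$, define a form $\tilde{g}$ as
\begin{itemize}
\item the pull-back of $g$, where neither $x$ nor $y$ projects into $\CV$,
\item $\sum\tilde{u}_i\wedge\beta_i$ on $\CV\times M_I$, and $\sum\beta'_i\wedge\tilde{u}_i$ on $M_{-I}\times\CV$,
\item zero on the $\mathbf{Q}_m$ for $m\notin I$.
\end{itemize}
These definitions match, by Lemmas~\ref{lemmodel} and \ref{lemnorm}. The form $\tilde{g}$ is closed, and it coincides with $g$ over the basepoint of $S^e$.

\begin{lemma}
The form $\tilde{g}$ extends to a closed form on $P\setminus\Delta_I$, which represents a propagator.
\end{lemma}
\begin{proof}
Let $m\in I$. The obstruction to extending $\tilde{g}$ over $\mathbf{Q}_m\setminus\Delta_m$ lies in $H^d(\mathbf{Q}_m\setminus\Delta_m,\partial\mathbf{Q}_m\setminus\Delta_m)$. It vanishes on the fibre over the basepoint, where $g$ is an extension. Since $d-e=3$, the Wang sequence shows that it comes from $H^3(Q_m\setminus\Delta_m,\partial Q_m\setminus\Delta_m)$. The Thom isomorphism for the diagonal gives an exact sequence
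$$H^3(V\times V,\partial(V\times V))\longrightarrow H^3(Q_m\setminus\Delta_m,\partial Q_m\setminus\Delta_m)\longrightarrow H^{4-d}(V,\partial V).$$
The cohomology of $(V,\partial V)$ lives in degrees $2$, $d-1$ and $d$, so that the two outer terms are zero. Hence the extension exists. Its support is relatively compact. Its residues can be read away from the boxes, where they are those of $g$.
\end{proof}

\subsection{Proof of the surgery formula}

Since $\gap(a,b,c)>\ell$, at least two of the forms $\tau^a\tilde{g}$, $\tau^b\tilde{g}$ and $\tau^c\tilde{g}$ vanish near any given $\mathbf{Q}_m$. We may also assume that $\tilde{g}$ vanishes near the whole of $\Delta_m$ for $|m|>D$. Indeed, the initial representative of $g_0$ does, and the modifications of Lemma~\ref{lemnorm} can be made away from these $\Delta_m$. For (2) and (3), this is clear. For (1), the restriction map $H^{d-2}(Q_m)\rightarrow H^{d-2}(Q_m\cap\Delta_m)$ is onto, so that $g$ is the differential, near $Q_m$, of a form that vanishes near $\Delta_m$.

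The three translates of $\tilde{g}$ are then primitives, and
$$\Theta_{a,b,c}(E(j))=\int_P\tau^a\tilde{g}\wedge\tau^b\tilde{g}\wedge\tau^c\tilde{g}.$$
The integrand vanishes on all the $\mathbf{Q}_m$. It also vanishes where neither point projects into $\CV$, because it is pulled back from $Z$ there, and $3(d-1)>2d$. Two regions remain, namely $\CV\times M'$ and $M'\times\CV$, where $M'=\TM\setminus\bigcup_mV_m^+$.

On the first one, $\tau$ acts as $t$ on the second factor, and the integral is
\begin{equation}
\label{eqfirst}
\sum_{i,i',i''}\pm\int_{\CV}\tilde{u}_i\wedge\tilde{u}_{i'}\wedge\tilde{u}_{i''}\;\int_{M'}t^a\beta_i\wedge t^b\beta_{i'}\wedge t^c\beta_{i''}.
\end{equation}
Since $\dim\CV=2d-3$, a non-zero term has one index equal to $0$ and two indices in $\{1,2\}$.

The integral over $M'$ is a triple linking number in the displaceable manifold $\TM$, for the three compact sets $\bigcup_{m\in I}V_{m+a}^+$, $\bigcup_{m\in I}V_{m+b}^+$ and $\bigcup_{m\in I}V_{m+c}^+$. By Lemma~\ref{lemmu}, we may compute it with other primitives. For $i\in\{0,1,2\}$, the core $C_i$ bounds in a ball, and its linking numbers with the cores of complementary dimension of the other $V_m$ vanish. Hence there is a closed form $\gamma_i$ on $\TM\setminus C_i$, with relatively compact support and with residue $[C_i]$, that vanishes near $V_m^+$ for all $m\neq0$. By Lemma~\ref{lemnorm}, we may replace $\beta_i$ with $\pm A(t)\gamma_i$. The integral over $M'$ becomes
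$$\pm\sum_{m,m',m''}A_mA_{m'}A_{m''}\;\mu\left([t^{a+m}C_i],[t^{b+m'}C_{i'}],[t^{c+m''}C_{i''}]\right).$$

The three exponents in each term are distinct. Each of these last numbers $\mu$ can be computed with primitives supported in the lifts of $O$ that contain the respective cores. It is therefore zero unless the three cores lie in the same lift of $O$. This happens exactly when $\{i,i',i''\}=\{0,1,2\}$ and
$$a+m+k_i=b+m'+k_{i'}=c+m''+k_{i''}.$$
In that case $\mu=\pm1$ by Lemma~\ref{lemlink}, with a sign that only depends on $(i,i',i'')$. Together with Lemma~\ref{lemmodel}, this shows that \eqref{eqfirst} equals
$$\sum_{\sigma}\pm N\left(a+k_{\sigma(0)},\,b+k_{\sigma(1)},\,c+k_{\sigma(2)}\right).$$

On $M'\times\CV$, the map $\tau$ acts as $t^{-1}$ on the first factor, and $\beta'_i$ may be replaced with $\pm A(t^{-1})\gamma_i$. The condition on the exponents becomes
$$a+m-k_i=b+m'-k_{i'}=c+m''-k_{i''},$$
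and we get the terms with $\varepsilon=-1$. This ends the proof of Proposition~\ref{propsur}. \qed

\section*{Appendix: Two Borromean computations}

Both computations rest on the following observation. Let $L$ be a compact properly embedded submanifold of a smooth manifold $Y$, with a trivialised tubular neighbourhood $\nu$. Let $\alpha$ and $\beta$ be closed forms with disjoint supports, of degrees $1$ and $\dim L$. Assume that $\alpha=df$ and $\beta=d\lambda$ near $\nu$, where $f$ and $\lambda$ vanish near $\partial Y$. Choose cut-off functions $\chi$ and $\chi'$ supported near $\nu$, such that $\chi'=1$ near $\nu$ and $\chi=1$ near the support of $\chi'$. The forms
$$\alpha'=\alpha-d(\chi f)\qquad\mbox{and}\qquad\beta'=\beta-d(\chi'\lambda)$$
vanish near $\nu$. Let $\omega$ be a closed form on $Y\setminus\inte(\nu)$ whose integral over a meridian sphere of $L$ is one. Then
\begin{equation}
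\label{eqstokes}
\int_{Y\setminus\nu}\alpha'\wedge\beta'\wedge\omega=\pm\int_Lf\beta.\tag{A.1}
\end{equation}
Indeed, $\alpha'\wedge\beta'=\alpha'\wedge\beta=-d(\chi f\beta)$, so that the left-hand side is $\pm\int_{\partial\nu}f\beta\wedge\omega$. The form $f\beta$ is closed on $\nu$ and vanishes near $\partial Y$. It may thus be replaced with the pull-back of its restriction to $L$, and (A.1) follows.

\begin{proof}[Proof of Lemma~\ref{lemlink}]
Let a circle $C_0$ and a $(d-2)$-sphere $C_2$ bound disjoint discs $F_0$ and $F_2$ in $\RR^d$. Take two small parallel meridian spheres of $C_0$ with opposite orientations. Let $C_1$ be their connected sum along an arc that misses $F_0$ and crosses $F_2$ once. The circle $C_0$ has linking number zero with $C_1$ and with $C_2$, and the three normal bundles are trivial.

Let $\alpha$ on $\RR^d\setminus C_2$ and $\beta$ on $\RR^d\setminus C_0$ be Thom forms of $F_2$ and $F_0$ with small supports. Both are exact near $C_1$. Apply (A.1) with $L=C_1$ and with a primitive $\omega$ of $[C_1]$. The forms $\alpha'$ and $\beta'$ are primitives of $\pm[C_2]$ and $\pm[C_0]$, so that $\mu=\pm\int_{C_1}f\beta$. The form $\beta$ vanishes on the connecting tube, and its integrals over the two meridian spheres are $1$ and $-1$. The function $f$ is constant on each of these spheres, with values that differ by one. Hence $\mu=\pm1$.
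\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemmodel}]
In $D^d$, take a properly embedded $(d-2)$-disc $L_0$ and two properly embedded arcs $L_1$ and $L_2$, which are parallel to the boundary across disjoint half-balls $H_0$, $H_1$ and $H_2$. Let $\nu_i$ be a tubular neighbourhood of $L_i$. The exterior of $L_0\cup L_1\cup L_2$ is $V$, and the cores of $V$ are meridians of the $L_i$. Let $v_i$ be a Thom form of $H_i$ on the exterior of $L_i$, with small support. The $v_i$ have disjoint supports, and their classes are dual to the cores.

Let $W$ be the exterior of $L_0\cup L_2$, and let $W'=W\cup\nu_0$. The space $W$ is homotopy equivalent to $S^1\vee S^{d-2}$. Let $s$ generate $\pi_1(W)$, and let $\mathfrak{m}\in\pi_{d-2}(W)$ be the meridian of $L_2$, joined to $L_1$ by a path that misses $H_0$. Let $\mathcal{E}(W)$ be the space of embeddings of $\nu_1$ into $W$ that are standard near $\partial D^d$, based at the inclusion. Following the core arc defines a homomorphism
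$$\operatorname{tr}\colon\pi_e\mathcal{E}(W)\longrightarrow\pi_{e+1}(W)=\pi_{d-2}(W).$$
It is onto. Indeed, a generic $e$-parameter family of arcs consists of embeddings, since $e+2<d$. The tangent vectors of such a family define an element of $\pi_{d-2}(S^{d-1})=0$, so that the family can be framed.

Shrinking $W'$ away from $H_0$ gives an embedding of $W'$ into $W$ that is isotopic to the identity of $W'$, by an isotopy supported near $H_0$. It induces a section of $\pi_e\mathcal{E}(W)\rightarrow\pi_e\mathcal{E}(W')$. Take an element with trace $s\mathfrak{m}$, and divide it by the value of this section on its image. We get a family $\iota\colon S^e\times\nu_1\rightarrow W$ with trace $(s-1)\mathfrak{m}$ that is null-homotopic in $\mathcal{E}(W')$.

Let $\nu\subset S^e\times W$ be the track of this family, and let $L\cong S^e\times L_1$ be its core. Define $\CV$ as the exterior of $L$ in $S^e\times W$. By isotopy extension, it is a bundle with fibre $V$ that is trivialised near its boundary.

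The forms $v_0$ and $v_2$, pulled back to $S^e\times W$, are exact near $\nu$ relative to the ends of $\nu$. For $v_0$, this is detected over the basepoint, where $v_0$ vanishes near $\nu_1$. For $v_2$, it holds because the trace is null-homologous. Apply the construction that precedes (A.1) to $\alpha=v_0$ and $\beta=v_2$, and set $\tilde{u}_0=\alpha'$ and $\tilde{u}_2=\beta'$. These forms coincide with $v_0$ and $v_2$ near $\partial\CV$.

Since $\iota$ is null-homotopic in $\mathcal{E}(W')$, the bundle $\CV\cup(S^e\times\nu_0)$ is trivial relative to its boundary and to the fibre over the basepoint. Pull $v_1$ back by such a trivialisation. The resulting form defines a class in
$$H^{d-2}(S^e\times L_0,S^e\times\partial L_0)\cong\RR.$$
This class is detected over the basepoint, where it vanishes. After subtracting an exact form supported near $S^e\times\nu_0$ and away from $S^e\times\partial D^d$, we get a closed form $\tilde{u}_1$ that vanishes near $S^e\times\nu_0$. It coincides with $v_1$ near $\partial\CV$.

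The cores of $V$ can be pushed into $\partial V$, so that the first two required properties hold. By (A.1),
$$\int_{\CV}\tilde{u}_0\wedge\tilde{u}_1\wedge\tilde{u}_2=\pm\int_Lfv_2.$$
On the universal covering of $W$, write $v_0=dF$, where $F$ vanishes on the preferred lift of $L_1$. Then $f$ is the pull-back of $F$ by the lift of $\iota$. The form $Fv_2$ is closed because $v_0\wedge v_2=0$, and its integral over $s^p\mathfrak{m}$ is $\pm p$, with a fixed sign. Thus $\int_Lfv_2$, which is the integral of $Fv_2$ over $(s-1)\mathfrak{m}$, equals $\pm1$.
\end{proof}

\end{document}
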